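\documentclass[11pt,reqno]{amsart}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,mathtools,microtype}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{Coro}{Corollary}[section]
\newcommand{\F}{\mathbb F}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\Br}{\mathrm{Br}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\wu}{\mathsf u}
\newcommand{\wv}{\mathsf v}
\newcommand{\ww}{\mathsf w}
\newcommand{\wg}{\mathsf g}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\str}{str}
\DeclareMathOperator{\Ext}{Ext}
\title[Moments up to the square-root barrier]{All moments of fixed order \(L\)-functions up to the square-root barrier}
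\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11M38, 11M32, 20F36, 16E45}
\keywords{Central values, secondary terms, function fields, multiple Dirichlet series, braid groups}
\begin{document}

\begin{abstract}
Let $q$ be a fixed prime power and let $n$ be prime to $q$. We consider
the $k$-th moment of central values of primitive Dirichlet $L$-functions
of order $n$ over $\F_q[T]$, with conductor of degree $N$. For all $n$ and
$k$, in the Kummer and non-Kummer settings alike, it is a finite sum
$\sum_jP_j(N)\omega_j^N$ with error $O((A\sqrt q)^N)$, where
$A=4n(6k)^k$ does not depend on $q$. The $P_j$ are polynomials and the
$\omega_j$ are algebraic numbers, which we do not compute. We also continue
each of Sawin's axiomatic multiple Dirichlet series in $r$ variables
meromorphically to $\Re s_i>1/2+\log_q(8r)$, whether or not its Weyl
groupoid is finite. The proof uses Hochschild homology and annular braid
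groups in place of functional equations.
\end{abstract}

\maketitle

\section{Introduction}
\subsection{Background}
Let $\chi$ run over the primitive Dirichlet characters of a fixed order
over $\F_q[T]$ with conductor of degree $N$. As $N\to\infty$ with $q$
fixed, a moment of $L_q(1/2,\chi)$ is expected to have a main term of size
about $q^N$, followed by smaller secondary terms. For quadratic characters,
Diaconu and Twiss~\cite{DT} conjectured that every moment from the fourth
onwards has infinitely many secondary terms, with exponents decreasing
to $1/2$.

Secondary terms have been separated in low moments. Florea~\cite{Florea}
treated the first quadratic moment, Diaconu~\cite{Diaconu} the third, and
Diaconu, Pa\c sol and Popa~\cite{DPP} a weighted fourth moment. Following
David, Florea and Lal\'in~\cite{DFL}, Hong~\cite{Hong4,Hong3} separated a
secondary term in the first quartic and cubic moments. Diaconu, Ion,
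Pa\c sol and Popa~\cite{DIPP} studied the first two moments for characters
of any order, over fields with enough roots of unity.

Such terms come from poles of multiple Dirichlet series. Sawin~\cite{Sawin}
constructed a general family of these series, and Sawin and
Whitehead~\cite{SW} proved functional equations for them. They classified
the cases with a finite groupoid of functional equations, where the series
is rational. High moments lead to infinite groupoids. Meromorphic
continuation is then the main open problem, apart from some affine cases;
see \cite{SW,PW}.

A second approach uses the homology of braid groups. For large $q$, the
results of Bergstr\"om, Diaconu, Petersen and Westerland~\cite{BDPW} and of
Miller, Patzt, Petersen and Randal-Williams~\cite{MPPRW} give the main term
of every quadratic moment with a small power saving. An extension to higher
order characters is announced in~\cite[Section 1.3]{DIPP}. Ellenberg and
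Shusterman~\cite{ES} and Ma~\cite{Ma} proved related vanishing theorems.
These methods bound the unstable homology trivially, so they cannot pass
the first secondary term.

\subsection{Main results}
Let $n\ge2$ be prime to $q$, and let $\mathcal O$ be a nonempty set of
divisors of $n$ greater than one. Let $\mathcal F(N)$ be the set of
primitive characters $\chi=\prod_{P\mid f}\chi_P$ whose conductor $f$ has
degree $N$ and whose local components $\chi_P$ all have order in
$\mathcal O$. Such a conductor is squarefree. We do not assume that
$q\equiv1\pmod n$.

\begin{theorem}\label{main}
Let $k_1,k_2\ge0$ be integers with $k=k_1+k_2\ge1$, and put $A=4n(6k)^k$.
There are algebraic numbers $\omega_1,\dots,\omega_J$ and polynomials
$P_1,\dots,P_J$ such that, as $N\to\infty$,
\begin{equation}\label{eq:main}
 \sum_{\chi\in\mathcal F(N)}
 L_q(\tfrac12,\chi)^{k_1}L_q(\tfrac12,\overline\chi)^{k_2}
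 =\sum_{j=1}^JP_j(N)\omega_j^N+O_{q,n,k}\bigl((A\sqrt q)^N\bigr).
\end{equation}
A formula of the same kind holds for the characters with a prescribed
restriction to $\F_q^\times$.
\end{theorem}

The error is $O(q^{(1/2+\delta)N})$ as soon as $q\ge A^{1/\delta}$. Thus
for large $q$ every moment has a complete expansion down to nearly the
square root of the size of the family. In view of~\cite{DT}, a finite
expansion is not expected to reach $O(q^{N/2})$ in general.

The family of~\cite{Hong4} is the case $\mathcal O=\{4\}$,
$q\equiv3\pmod4$, with $N=2g/3+2$. Its first moment is evaluated there
with error $O(q^{(16/33+\eps)g})$.

\begin{Coro}\label{quartic}
Let $\delta>0$, $q\equiv3\pmod4$ and $q\ge(16(6k)^k)^{2/(3\delta)}$.
There are finitely many algebraic numbers $\omega_j$ and polynomials $P_j$
such that, for $g\in3\Z_{\ge0}$,
\[
 \sum_{\substack{\chi\ \mathrm{primitive\ quartic}\\
 \chi^2\ \mathrm{primitive},\ \operatorname{genus}(\chi)=g}}
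 L_q(\tfrac12,\chi)^{k_1}L_q(\tfrac12,\overline\chi)^{k_2}
 =\sum_jP_j(g)\omega_j^g+O_{q,k}\bigl(q^{(1/3+\delta)g}\bigr).
\]
\end{Coro}

Now let $\psi$ be a character of $\F_q^\times$ and $M$ a symmetric
$r\times r$ integer matrix. Sawin's series is
\[
 Z(x;q,\psi,M)=\sum_{f_1,\dots,f_r\ \mathrm{monic}}
 a(f_1,\dots,f_r)\,x_1^{\deg f_1}\cdots x_r^{\deg f_r},
 \qquad x_i=q^{-s_i}.
\]
Its coefficients are determined by five axioms, recalled in
Section~\ref{sec:sawin}. The family includes the Kac--Moody series attached
to all quadratic moments~\cite[Section 1]{Sawin}.

\begin{theorem}\label{sawin}
For all $q$, $\psi$ and $M$, the series $Z(x;q,\psi,M)$ continues
meromorphically to
\[
 |x_1|+\dots+|x_r|<\frac1{8\sqrt q},
\]
and in particular to $\Re s_i>1/2+\log_q(8r)$. On each compact subset, its
poles are removed by multiplying by a nonzero polynomial.
\end{theorem}

Both theorems are existence statements. We do not determine the
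$\omega_j$, the $P_j$ or the polar divisors. In particular, for $n=2$ we
obtain an expansion of the kind predicted in~\cite{DT}, but not the
predicted formulas for its terms. The terms of \eqref{eq:main} that exceed
the error are unique, so the asymptotic formulas cited above identify the
largest of them whenever they apply.

\subsection{Main contributions and method of proof}
The coefficients of our series are traces of Frobenius on the homology of
braid groups. Index the homology in degree $i$ on $m$ strands by $j=m-i$.
Its eigenvalues then contribute at most $q^{(m+j)/2}$ each. We must
therefore show that the contribution of $j>\eps m$ satisfies a linear
recurrence, up to terms with $j\le\eps m+O(1)$.

The first contribution is a criterion for such a recurrence. We introduce
a bimodule over a differential graded algebra, called a \emph{small unit},
which plays the part of local cohomology above the slope $\eps$. If it
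exists, the required recurrence holds for every automorphism with suitable
eigenvalue bounds. No compatibility between the bimodule and the
automorphism is needed. This matters because our construction of the
bimodule does not respect Frobenius.

The second contribution is that construction. We degenerate a quantum
shuffle algebra, in finitely many steps, to a tensor product for which a
small unit is explicit. We then deform the small unit back and transfer it
to the chains of the annular braid groups. On these chains Frobenius acts
by an algebra automorphism.

Several ideas come from earlier work. The link between braid groups and
shuffle algebras is due to Ellenberg, Tran and Westerland~\cite{ETW};
Hoang~\cite{Hoang} treated annular braid groups. Localizing above a slope
follows the approach of Randal-Williams~\cite{RW} to higher order
homological stability. Our degeneration is a Harder--Narasimhan version,
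in the spirit of~\cite{Reineke}, of Kharchenko's basis
theorem~\cite{Kharchenko}. Degenerations of this type were applied to
cohomology by Ginzburg and Kumar~\cite{GK}. Traces on twisted Hochschild
homology are used in~\cite{Polishchuk,BPW}.

\subsection{Organization of the paper}
Section~\ref{sec:prelim} states a general continuation theorem and collects
facts about braid groups. Section~\ref{sec:units} develops small units,
and Section~\ref{sec:traces} derives the recurrence from them.
Section~\ref{sec:shuffle} constructs a small unit for shuffle algebras.
Section~\ref{sec:annular} proves the continuation theorem. The results
above are deduced in Section~\ref{sec:proof}.

\section{Preliminaries}\label{sec:prelim}
\subsection{Colored sets and their generating series}
Fix $n$ prime to $q$ and an isomorphism
$\iota:\mu_n(\overline\F_q)\to\mu_n(\C)$. Let $G$ be a finite abelian group
with an automorphism $\sigma$ and a biadditive map
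\[
 b:G\times G\to\Z/n,\qquad q\,b(\sigma\lambda,\sigma\mu)=b(\lambda,\mu).
\]
Let $I$ be a set of \emph{colors} with a permutation of finite order, also
called $\sigma$. Each color $i$ has a \emph{type} $[i]\in G$, a
\emph{size} $d(i)\in\Z_{\ge1}$, a parity, and a variable $x_i$. We assume
that $[\sigma i]=\sigma[i]$, that $\sigma$ preserves the other three data,
and that there are finitely many colors of each size.

A \emph{colored set} is a finite Galois-stable set
$\Sigma\subset\overline\F_q$ with a map $c:\Sigma\to I$ such that
$c(z^q)=\sigma c(z)$. Put
\begin{equation}\label{eq:symbol}
 a(\Sigma,c)=\operatorname{sgn}\cdot\prod_O
 \iota\Bigl((z-z')^{(q^{|O|}-1)\,b([c(z)],[c(z')])/n}\Bigr).
\end{equation}
Here $O$ runs over the Frobenius orbits of ordered pairs of distinct points
of $\Sigma$, the pair $(z,z')$ lies in $O$, and $\operatorname{sgn}$ is the
sign of Frobenius on the points of odd color. The condition on $b$ makes
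the exponent an integer and the factor independent of $(z,z')$. Define
\[
 Z(x)=\sum_{(\Sigma,c)}a(\Sigma,c)\prod_{z\in\Sigma}x_{c(z)}.
\]

\begin{theorem}\label{general}
For every $\eps>0$ there is a polynomial $p(x)$ with algebraic coefficients
and $p(0)=1$ such that the power series $p(x)Z(x)$ converges absolutely
when
\begin{equation}\label{eq:region}
 \sum_{i\in I}q^{1/2+\eps d(i)}|x_i|<\frac12.
\end{equation}
\end{theorem}

The proof occupies Sections~\ref{sec:units}--\ref{sec:annular}. There we
fix $\eps$, which we may take to be irrational.

\subsection{Braid groups}
Let $\beta_0,\dots,\beta_{m-1}$ be the standard generators of the braid
group $\Br_{m+1}$ on the strands $0,\dots,m$. The commuting elements
\[
 y_a=\beta_{a-1}\cdots\beta_0\beta_0\cdots\beta_{a-1}\qquad(1\le a\le m)
\]
move strand $a$ once around the preceding strands. The \emph{annular braid
group} $\Br_{1,m}$ is the stabilizer of strand $0$. It is the Artin group
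of type $B_m$ with generators $y_1,\beta_1,\dots,\beta_{m-1}$, and the last
$m-1$ of these generate a copy of $\Br_m$. Inverting the annulus gives a
second system of standard generators,
\begin{equation}\label{eq:second}
 y_m^{-1},\ \beta_{m-1},\ \dots,\ \beta_1.
\end{equation}
Placing one annulus inside another gives associative homomorphisms
\begin{equation}\label{eq:stack}
 \Br_{1,m}\times\Br_{1,m'}\longrightarrow\Br_{1,m+m'}.
\end{equation}
They are the inclusion on the first factor. On the second they send $y_a$
to $y_{m+a}$ and $\beta_a$ to $\beta_{m+a}$.

We write $C_*$ for the normalized bar complex of a group.

\begin{lemma}[{\cite{Salvetti,Squier}}]\label{salvetti}
Let $\mathfrak B$ be an Artin group of finite type with standard generating
set $\Delta$. The trivial module has a free resolution with one generator
in degree $|\Delta'|$ for each $\Delta'\subseteq\Delta$. The generators
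indexed by subsets of $\Delta'$ give the same resolution for the subgroup
$\mathfrak B_{\Delta'}$ generated by $\Delta'$.
\end{lemma}

Hence $\dim H_*(\mathfrak B,W)\le2^{|\Delta|}\dim W$ for any representation
$W$. Moreover, the total complex of the cube
$\Delta'\mapsto C_*(\mathfrak B_{\Delta'},W)$ has homology only in degree
$|\Delta|$, where it is $W$. Indeed, every generator except the top one
contributes an acyclic subcube.

\subsection{The Galois action}
On the space of distinct points $z_0,\dots,z_m$ of the line, use the
tangential base point
\begin{equation}\label{eq:base}
 z_0=0,\qquad z_a=t_at_{a+1}\cdots t_m .
\end{equation}
The absolute Galois group of $\mathbb Q$ acts on the coefficients of
Puiseux series in the $t_a$, and hence on the profinite completion of
$\Br_{m+1}$.

\begin{theorem}[Ihara and Matsumoto~\cite{IM}]\label{IM}
Let $\gamma$ be a Galois element with cyclotomic character $\nu$. There is
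a profinite word $f$ in two letters, depending only on $\gamma$, such that
$\gamma(\beta_0)=\beta_0^\nu$ and, for $a\ge1$,
\[
 \gamma(y_a)=y_a^\nu,\qquad
 \gamma(\beta_a)=f(y_a,\beta_a^2)^{-1}\beta_a^\nu f(y_a,\beta_a^2).
\]
\end{theorem}

These formulas are unchanged by shifting $a$. Therefore the profinite
completion of \eqref{eq:stack} is Galois equivariant.

\section{Small units}\label{sec:units}
\subsection{Definitions}
Let $\Lambda$ be an abelian group with a homomorphism $d:\Lambda\to\Z$,
called the size. Our complexes are over $\C$ and are graded by $\Lambda$.
The cohomological degree is denoted by $j$, and the \emph{level} of a
homogeneous element is
\[
 \varphi=j-\eps d.
\]
A complex is \emph{small} if, for each real $c$, its cohomology of level at
least $c$ is finite dimensional. Shifts, cones and tensor products over
$\C$ preserve smallness.

Let $S=\bigoplus_\lambda\C e_\lambda$ be a finite product of copies of
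$\C$. An \emph{admissible algebra} is a $\Lambda$-graded differential
graded algebra $D=\bigoplus_{d\ge0}D_d$ such that $D_0=S$, each $H(D_d)$ is
finite dimensional, and the bar construction
\[
 B(D)=\bigoplus_{m\ge0}(D_{>0}[1])^{\otimes_Sm}\simeq S\otimes_DS
\]
is small. Tensor products over algebras are derived, and modules may have
unbounded size. Filter the two-sided bar construction by the size of its
middle factor. This shows that, as a graded vector space,
\begin{equation}\label{eq:tensor}
 H(X\otimes_DY)\ \text{ is a subquotient of }\
 H(X)\otimes H(B(D))\otimes H(Y).
\end{equation}
In particular, $X\otimes_DY$ is small if $X$ and $Y$ are.

A \emph{small unit} for $D$ is a map of bimodules $\Gamma\to D$ such that
$\Gamma$ is small and the maps $\Gamma\otimes_DS\to S$ and
$S\otimes_D\Gamma\to S$ are quasi-isomorphisms. Its existence depends only
on the quasi-isomorphism class of $D$. The name is explained by the
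following lemma.

\begin{lemma}\label{unit}
Let $\Gamma$ be a small unit. Then $\Gamma\otimes_DX\to X$ is a
quasi-isomorphism for every small left module $X$, and likewise for right
modules.
\end{lemma}
\begin{proof}
A module concentrated in one size is a complex of $S$-modules, so the claim
holds for it. It therefore holds for $X_{\ge-a}/X_{>a}$. Since $X$ is small,
the highest levels in the cohomology of $X_{>a}$ and of $X/X_{\ge-a}$ tend
to $-\infty$ as $a\to\infty$. By \eqref{eq:tensor}, the same is true after
tensoring with $\Gamma$. Hence the cone of $\Gamma\otimes_DX\to X$ has no
cohomology at any level.
\end{proof}

We record some examples. A small algebra is its own small unit. Next let
$D=\C[\xi]$, where $\xi$ has degree two and positive size. Its level is
nonzero because $\eps$ is irrational. If $\varphi(\xi)<0$, then $D$ is
small. If $\varphi(\xi)>0$, the fiber of $\C[\xi]\to\C[\xi^{\pm1}]$ is a
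small unit. Finally, a tensor product of small units is a small unit for
the tensor product algebra, and small units persist when the multiplication
is twisted by a bicharacter of $\Lambda$.

\subsection{Transfer along a homomorphism}
\begin{proposition}\label{transfer}
Let $R\to D$ be a homomorphism of admissible algebras over the same $S$.
Suppose that $S\otimes_RD$ and $D\otimes_RS$ are small. If $R$ has a small
unit $\Gamma_R$, then $D$ has a small unit.
\end{proposition}
\begin{proof}
As a left $R$-module, $D$ has a semifree resolution with generators
$H(S\otimes_RD)$. So $X\otimes_RD$ is small whenever $X$ is, and the same
holds on the other side. In particular
\[
 \Gamma'=\Gamma_R\otimes_RD,\qquad E=D\otimes_R\Gamma_R\otimes_RD
\]
are small. Let $L_1$ be the cone of the bimodule map $E\to D$, and let $L$
be the homotopy colimit of
\[
 D\longrightarrow L_1\longrightarrow L_1\otimes_DL_1\longrightarrow\cdots,
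\]
where each new factor is added on the right. Let $\Gamma$ be the fiber of
$D\to L$. It is the homotopy colimit of the fibers of
$D\to L_1^{\otimes a}$. These are finite extensions of tensor powers of
$E$, so they are small.

Let $X$ be a small right $D$-module. By Lemma~\ref{unit},
$X\otimes_DE\simeq X\otimes_RD$, and the map from this complex to $X$ is
surjective on cohomology. Hence $X\to X\otimes_DL_1$ is zero on cohomology.
Its target is again small, so iteration gives $X\otimes_DL=0$.

Taking $X=S$ gives $S\otimes_D\Gamma\simeq S$. Taking $X=\Gamma'$ gives the
first quasi-isomorphism in
\[
 \Gamma'\xleftarrow{\ \sim\ }\Gamma'\otimes_D\Gamma
 =\Gamma_R\otimes_R\Gamma\xrightarrow{\ \sim\ }\Gamma .
\]
The second follows from Lemma~\ref{unit}, as $\Gamma$ is a colimit of small
modules. Both are maps of right $D$-modules compatible with the maps to
$D$. Therefore $\Gamma$ is small, and
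$\Gamma\otimes_DS\simeq\Gamma_R\otimes_RS\simeq S$.
\end{proof}

\subsection{Filtered deformations}
\begin{proposition}\label{deform}
Let $R$ be admissible, with $S=\C$ and each $R_d$ finite dimensional.
Suppose that $R$ has an increasing multiplicative $\Z$-filtration by
$\Lambda$-graded subcomplexes, finite on each $R_d$. If $R'=\gr R$, graded
by $\Lambda\times\Z$, is admissible and has a small unit $\Gamma'$, then
$R$ has a small unit.
\end{proposition}
\begin{proof}
Let $\mathbf R$ be the Rees algebra over $\C[h]$, so that $\mathbf R/h=R'$
and $\mathbf R/(h-1)=R$. We call the extra grading the Rees degree. The
element $h$ has Rees degree one, size zero and level zero. We work in the
derived category of graded $\mathbf R$-bimodules over $\C[h]$.

Let $L'$ be the cone of $\Gamma'\to R'$. We claim that every morphism from
a small object $X$ to $L'$ is zero. By adjunction we may replace $X$ by the
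small $R'$-bimodule $X/h$. Lemma~\ref{unit} gives $L'\otimes_{R'}X=0$ and
$\Gamma'\otimes_{R'}L'=0$. Thus in the composite
$X\to L'\to L'\otimes_{R'}L'$ the second map is invertible, while the
composite factors through $L'\otimes_{R'}X=0$. This proves the claim.

Consider the objects $Y$ that fit in a triangle $Y^{\rm s}\to Y\to Y^\perp$,
where $Y^{\rm s}$ is small and $Y^\perp$ receives no nonzero morphism from
a small object. As for any semiorthogonal pair, they form a triangulated
subcategory on which $Y^{\rm s}$ and $Y^\perp$ are exact functors. It
contains $R'$ by the claim, and hence every $\mathbf R/h^a$. Put
$\Gamma_a=(\mathbf R/h^a)^{\rm s}$. The fiber of $\Gamma_{a+1}\to\Gamma_a$
is $\Gamma'$ with its Rees degree raised by $a$. Since
$L'\otimes_{\mathbf R}\C[h]=L'\otimes_{R'}\C=0$, we have
\begin{equation}\label{eq:finite}
 \Gamma_a\otimes_{\mathbf R}\C[h]\simeq\C[h]/h^a.
\end{equation}

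Let $\mathbf\Gamma$ be the homotopy limit of the $\Gamma_a$. It maps to the
homotopy limit of the $\mathbf R/h^a$, which is $\mathbf R$. As $\Gamma'$
is small, the following holds.
\begin{itemize}
\item[$(*)$] Given $r$ and $c$, for large $a$ the map
$\mathbf\Gamma\to\Gamma_a$ is an isomorphism on the cohomology of Rees
degree at most $r$ and level at least $c$.
\end{itemize}
So in any one Rees degree, the cohomology of $\mathbf\Gamma$ of level at
least $c$ has dimension at most the total dimension of the cohomology of
$\Gamma'$ of level at least $c$. The cohomology of
$\Gamma=\mathbf\Gamma/(h-1)$ is the direct limit of these spaces under $h$.
Hence $\Gamma$ is a small $R$-bimodule, and it maps to $R$.

In each size, the bar construction of $\mathbf R$ over $\C[h]$ is a finite
graded free complex. It is therefore homotopy equivalent to one with basis
$H(B(R')_d)$. As in \eqref{eq:tensor}, it follows that
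$H(X\otimes_{\mathbf R}\C[h])$ is a subquotient of $H(X)\otimes H(B(R'))$.
Take for $X$ the cone of $\mathbf\Gamma\to\Gamma_a$. Its levels are bounded
above independently of $a$, so only a fixed finite dimensional part of
$H(B(R'))$ contributes to a given level. By $(*)$,
$X\otimes_{\mathbf R}\C[h]$ has no cohomology of a given level and Rees
degree once $a$ is large. Now \eqref{eq:finite} gives
$\mathbf\Gamma\otimes_{\mathbf R}\C[h]\simeq\C[h]$, and so
$\Gamma\otimes_R\C\simeq\C$. The other side is symmetric.
\end{proof}

\section{Traces of automorphisms}\label{sec:traces}
In this section $\Lambda$ is free on elements of positive size, and $D$ is
supported on their nonnegative combinations $\alpha$. We write $x^\alpha$
for the corresponding monomials and $\str$ for the alternating trace.

\begin{proposition}\label{trace}
Let $D$ be admissible with each $D_d$ finite dimensional, and suppose that
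$D$ has a small unit. Let $F$ be an automorphism of $D$ whose eigenvalues
on $H^j(D)$ are algebraic and of absolute value at most $q^{j/2}$. For
$Fe_\lambda=e_\lambda$, put
\[
 T_\lambda(x)=\sum_\alpha\str\bigl(F\mid e_\lambda H(D)_\alpha\bigr)x^\alpha .
\]
There is a polynomial $p$ with algebraic coefficients and $p(0)=1$ such
that every $pT_\lambda$ converges absolutely wherever
\[
 \sum_\alpha\dim H(D)_\alpha\,q^{\eps d(\alpha)/2}|x^\alpha|<\infty .
\]
\end{proposition}

The proof takes up the rest of the section.

\subsection{Reduction to a statement about weights}
Give the generalized eigenspace of $F$ with eigenvalue $\theta$ the
\emph{weight} $w=2\log_q|\theta|$. This is a grading of the differential
graded algebra $D$. The subalgebra $S$ has weight zero, and $w\le j$ on
$H^j(D)$. Let $K$ be the ring of polynomials in $x$ and in real powers of a
new variable $v$. Define a homomorphism $g:D\to D\otimes K$ by
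\[
 g(a)=v^{w(a)}x^\alpha F(a)\qquad(a\in D_\alpha),
\]
and put $T_\lambda(v,x)=\str(e_\lambda g\mid D)$. This trace may be
computed on cohomology, and $T_\lambda(1,x)=T_\lambda(x)$. We shall find
$p\in K$ with $p(v,0)=1$, and a constant $C$, such that
\begin{equation}\label{eq:goal}
 p(v,x)T_\lambda(v,x)\ \text{ has no monomial $v^wx^\alpha$ with }
 w>\eps d(\alpha)+C.
\end{equation}

This suffices. Condition \eqref{eq:goal} is a linear system with algebraic
coefficients in the finitely many coefficients of $p$, so we may take these
to be algebraic. After we discard the monomials that cancel by
\eqref{eq:goal}, the coefficient of $x^\alpha$ involves only eigenvalues of
weight at most $\eps d(\alpha)+O(1)$. At $v=1$ it is therefore
\[
 \ll q^{\eps d(\alpha)/2}\sum_{\alpha'}\dim H(D)_{\alpha-\alpha'},
\]
where $\alpha'$ runs over the exponents occurring in $p$. So $p(1,x)$ has
the required property.

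\subsection{Construction of the polynomial}
Write $B=B(D)$, and let $\mathcal P=D\otimes_SB\otimes_SD$ be the bar
resolution of the bimodule $D$. For a bimodule $X$, let $X_g$ be
$X\otimes K$ with the right action twisted by $g$. Let $\mathcal C(X)$ be
the part of $\Lambda$-degree zero of the Hochschild complex
\[
 \mathcal P\otimes_{D\otimes D^{\rm op}}X_g ,
\]
where the elements of $K$ are regarded as scalars. It is spanned by tensors
$[a_1|\cdots|a_m]\otimes y$ in $B_\alpha\otimes X_{-\alpha}$. The
differential is the sum of the differentials of $B$ and $X$ and of two
outer terms, which involve $a_my$ and $y\,g(a_1)$. The complex
$\mathcal C(D)$ has zero differential, and the idempotents fixed by $F$
form a basis of it.

Let $\Gamma\to D$ be a small unit, and let $L$ be its cone.

\begin{lemma}\label{torsion}
Some $p\in K$ with $p(v,0)=1$ annihilates $H^0(\mathcal C(L))$.
\end{lemma}
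\begin{proof}
Omit the two outer terms of the differential. The resulting complex is
defined over $\C$, and its cohomology $H$ is a summand of
$\bigoplus_\alpha H(B_\alpha)\otimes H(L_{-\alpha})$. For $\alpha\ne0$ we
have $L_{-\alpha}=\Gamma_{-\alpha}[1]$. In total size zero the level equals
the degree. Since $B\otimes\Gamma$ is small, $H$ is finite dimensional in
each degree.

The outer terms lower the size of the factor in $B$. The homological
perturbation lemma therefore applies, with finite sums. It gives a
$K$-linear differential $\partial$ on $H\otimes K$ and a homotopy
equivalence with $\mathcal C(L)$.

At $x=0$ the term involving $y\,g(a_1)$ vanishes. The complex is then
independent of $v$ and is a summand of $S\otimes_DL$, which is acyclic.
Choose a contraction $\eta$ of $(H,\partial|_{x=0})$, and put
$U=\partial\eta+\eta\partial$. This is a null-homotopic chain map, equal to
the identity at $x=0$. Take $p=\det(U\mid H^0\otimes K)$. By the
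Cayley--Hamilton theorem, multiplication by $p$ in degree zero is $U$ times
a polynomial in $U$. Hence it is zero on cohomology.
\end{proof}

By the long exact sequence, there is a cycle $c\in\mathcal C(\Gamma)$ of
degree zero whose image in $\mathcal C(D)$ is $pe_\lambda$.

\subsection{Vanishing of the large weights}
Let $D^*$ be the graded dual of $D$, a right $D$-module. Let $u$ run over a
basis of $D$ that is homogeneous for all the gradings. For a bimodule $X$,
sending $y\in X$ to the linear map $u\mapsto y\,g(u)$ gives a bimodule map
\[
 X_g\longrightarrow(X\otimes D^*)[v^{\mathbb R}][[x]],\qquad
 y\longmapsto\sum_u\pm\,y\,g(u)\otimes u^*.
\]
It induces a chain map $\rho$ from $\mathcal C(X)$ to power series with
coefficients in
\[
 \mathcal Y(X)=\bigl(D^*\otimes_D\mathcal P\otimes_DX\bigr)_0
 =\bigl(D^*\otimes_SB\otimes_SX\bigr)_0 ,
\]
where the subscript denotes $\Lambda$-degree zero. The map $\rho$ is
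natural in $X$, and the differential of $\mathcal Y(X)$ does not involve
$v$ or $x$. Evaluation gives chain maps
\[
 \mathcal Y(\Gamma)\longrightarrow\mathcal Y(D)\longrightarrow\C .
\]
The second takes $\rho(e_\lambda)$ to $T_\lambda(v,x)$. So the composite
takes $\rho(c)$ to $pT_\lambda$. Let $z$ be the coefficient of
$v^wx^\alpha$ in $\rho(c)$. It is a cycle of degree zero in
$\mathcal Y(\Gamma)$, and it is enough to show that it is a boundary when
$w-\eps d(\alpha)$ is large.

Choose $C_1$ bounding the sizes of the factors in $B$ and the exponents of
$v$ that occur in $c$. Choose $C_2\ge0$ such that $w(a)\le C_2d(a)$ for
homogeneous $a\in D$ of size at most $C_1$. Let
$\mathcal Y'\subset\mathcal Y(\Gamma)$ be spanned by the tensors
$u^*\otimes\mathbf a\otimes y$ with
\[
 d(\mathbf a)\le C_1,\qquad d(u)\le d(\alpha),\qquad
 w(u)-C_2d(\mathbf a)\ge w-C_1-C_1C_2 .
\]
It contains $z$. It is also a subcomplex. The only term of the differential
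that lowers $w(u)$ moves the first entry $a_1$ of $\mathbf a$ onto $u^*$.
This lowers $w(u)$ by $w(a_1)\le C_2d(a_1)$, and lowers both $d(\mathbf a)$
and $d(u)$ by $d(a_1)$.

Filter $\mathcal Y'$ by $d(\mathbf a)$. The cohomology of the graded pieces
is spanned by tensors $u^*\otimes\mathbf a\otimes y$ of cohomology classes
satisfying the same three inequalities. If such a tensor has degree zero,
then $\varphi(u)=\varphi(\mathbf a)+\varphi(y)$. This is at most a constant
$C_3$, because $B$ and $\Gamma$ are small. Consequently
\[
 w-C_1-C_1C_2\le w(u)\le j(u)\le\eps d(\alpha)+C_3 .
\]
Thus $H^0(\mathcal Y')=0$ when $w>\eps d(\alpha)+C_1+C_1C_2+C_3$. This
proves \eqref{eq:goal} and Proposition~\ref{trace}.\qed

\section{Quantum shuffle algebras}\label{sec:shuffle}
\subsection{Notation and the case of one letter}
Let $I$ be a set of letters of positive integral size, with finitely many
of each size. Let $\mathfrak q$ be a bicharacter of $\Z^{(I)}$ whose values
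are roots of unity. The \emph{quantum shuffle algebra} $\Sh(I)$ has the
words in $I$ as a basis. The product of $\wu$ and $\wv$ is the sum of their
shuffles, with a factor $\mathfrak q(i,i')$ whenever a letter $i'$ of $\wv$
is placed before a letter $i$ of $\wu$.

Let $\mathcal A$ be a connected graded algebra, finite dimensional in each
size. Write $\Omega(\mathcal A)$ for the cobar construction of its graded
dual, with $\mathcal A_\alpha^*$ placed in $\Lambda$-degree $\alpha$. Its
cohomology is $\Ext_{\mathcal A}(\C,\C)$. It is admissible, since its bar
construction is quasi-isomorphic to $\mathcal A^*$ in degree zero. Up to
quasi-isomorphism, $\Omega$ takes tensor products to tensor products and
bicharacter twists to bicharacter twists.

\begin{lemma}\label{one}
If $I$ has one letter $i$, then $\Omega(\Sh(I))$ has a small unit.
\end{lemma}
\begin{proof}
The structure constants of $\Sh(I)$ are the Gaussian binomial coefficients
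at $\mathfrak q(i,i)$. Let $e$ be the order of this root of unity. Then
$\Sh(I)$ is $\C[X]$ if $e=1$, and is $\C[X]/(X^e)\otimes\C[X']$ otherwise.
The algebra $\Omega(\C[X])$ has finite dimensional cohomology, so it is
small. The cohomology of $\Omega(\C[X]/(X^e))$ is free of rank two over
$\C[\xi]$, for a central class $\xi$ of degree two. A cocycle representing
$\xi$ gives a homomorphism $\C[\xi]\to\Omega(\C[X]/(X^e))$, and
Proposition~\ref{transfer} applies to it.
\end{proof}

\subsection{The general case}
\begin{proposition}\label{shuffle}
The $\Z^{(I)}$-graded algebra $\Omega(\Sh(I))$ has a small unit.
\end{proposition}
\begin{proof}
Fix an integer $m>1/\eps$, and call a nonempty word \emph{short} if its
size is at most $m$. If $\mathcal A$ vanishes in sizes $1,\dots,m$, then
$j\le d/m$ on $\Omega(\mathcal A)$, so $\Omega(\mathcal A)$ is small. This
settles the case in which there are no short words. We use induction on
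their number.

Choose a short letter $i$. Let $n_i(\ww)$ be the number of times it occurs
in $\ww$, and call $n_i(\ww)/d(\ww)$ the \emph{slope} of $\ww$. Let
$\mu_1>\dots>\mu_s$ be the slopes of the short words, so that
$\mu_1=1/d(i)$. Define additive functions
\[
 \theta_t=m!\,(n_i-\mu_td)\in\Z\qquad(1\le t\le s).
\]
A \emph{$t$-peak} of $\ww$ is a prefix, possibly empty, at which $\theta_t$
is largest. Put
\[
 h(\ww)=\sum_t\theta_t(\text{a $t$-peak of }\ww),\qquad
 r(\ww)=\sum_t\bigl(\#\{\text{$t$-peaks of }\ww\}-1\bigr).
\]

A shuffle $\ww$ of $\wu$ and $\wv$ is a monotone path in the grid of pairs
of prefixes. Hence $h(\ww)\le h(\wu)+h(\wv)$, with equality exactly when
the path meets a pair of $t$-peaks for every $t$. In that case the
$t$-peaks of $\ww$ are the pairs of $t$-peaks on the path. Then
$r(\ww)\le r(\wu)+r(\wv)$, with equality exactly when
\begin{itemize}
\item[$(\dagger)$] for every $t$, the path contains a maximal chain of
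pairs of $t$-peaks.
\end{itemize}
Thus $h$ filters $\Sh(I)$, and $r$ filters $\gr_h\Sh(I)$. The product in
$\gr_r\gr_h\Sh(I)$ retains the shuffles that satisfy $(\dagger)$.

We now identify this algebra. The function $\theta_{t+1}-\theta_t$ is
positive on letters, so every $t$-peak is a prefix of every $(t+1)$-peak.
Cutting at the first and last $t$-peak for each $t$ gives a factorization
\begin{equation}\label{eq:HN}
 \ww=\wg_0\ww_1\wg_1\cdots\ww_s\wg_s .
\end{equation}
Let $I_t$ be the set of nonempty words on which $\theta_t=0$ and whose
proper nonempty prefixes have $\theta_t<0$. The $t$-peaks cut $\ww_t$ into
elements of $I_t$. The word $\wg_t$ lies in the set $W_t$ of words whose
nonempty prefixes have $\theta_t<0$ and whose nonempty suffixes have
$\theta_{t+1}>0$. Here the first condition is omitted for $t=0$ and the
second for $t=s$.

Conversely, take any words $\ww_t$ in the alphabets $I_t$ and any
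$\wg_t\in W_t$. In the product \eqref{eq:HN}, every nonempty suffix of the
part before $\ww_t$ has $\theta_t>0$. Every nonempty prefix of the part
after it has $\theta_t<0$. So the product has exactly this factorization,
and \eqref{eq:HN} is a bijection.

The set $W_t$ is closed under shuffles, so it spans a subalgebra
$\mathcal A_t$. Condition $(\dagger)$ says that corresponding factors of
$\wu$ and $\wv$ are shuffled separately, and that the elements of $I_t$ in
the factors $\ww_t$ are kept intact. Crossings between different factors
contribute a bicharacter of their multidegrees. Therefore
$\gr_r\gr_h\Sh(I)$ is a bicharacter twist of
\[
 \mathcal A_0\otimes\Sh(I_1)\otimes\mathcal A_1\otimes\cdots
 \otimes\Sh(I_s)\otimes\mathcal A_s ,
\]
where each $I_t$ carries the bicharacter induced by $\mathfrak q$.

A nonempty word in $W_t$ has slope different from all of
$\mu_1,\dots,\mu_s$, so it is not short. Hence $\Omega(\mathcal A_t)$ is
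small. We have $I_1=\{i\}$, which is covered by Lemma~\ref{one}. For
$t\ge2$, the short words in $I_t$ are short words in $I$ other than $i$, so
the induction hypothesis applies. It follows that
$\Omega(\gr_r\gr_h\Sh(I))$ has a small unit graded by the multidegrees of
all the factors. The total multidegree, $h$ and $r$ are linear functions of
these. Finally, the dual of a filtration on $\mathcal A$ induces a
filtration on $\Omega(\mathcal A)$ with graded algebra
$\Omega(\gr\mathcal A)$. Two applications of Proposition~\ref{deform}
finish the proof.
\end{proof}

\section{The annular algebra and analytic continuation}\label{sec:annular}
We return to the data of Section~\ref{sec:prelim}. Fix a prime
$\ell\nmid q$ and identify $\overline{\mathbb Q}_\ell$ with $\C$. Let $V$
have basis $I$, so that the words of length $m$ form a basis of
$V^{\otimes m}$. We write $[\ww]$ for the sum of the types of the letters
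of $\ww$, and let $x$ act on $\ww$ by the product of their variables. All
constructions are made in one size at a time, where the ranks are finite.

\subsection{The trace formula}
\begin{lemma}\label{lefschetz}
There are a root of unity $\zeta$, a bicharacter $\kappa$ of $G$ and a
Galois element $\gamma$, independent of $m$, with the following property.
Let the braid generators act on adjacent letters by
\[
 i\,i'\longmapsto\pm\zeta^{b([i],[i'])}\,i'\,i,
\]
with the minus sign when both letters are odd. Let $\Fr$ act on the
profinite braid group through $\gamma$, and on words by
\begin{equation}\label{eq:frob}
 \Fr(i_1\cdots i_m)=\prod_{a<a'}\kappa([i_a],[i_{a'}])\cdot
 (\sigma^{-1}i_1)\cdots(\sigma^{-1}i_m).
\end{equation}
These actions are compatible. The contribution to $Z(x)$ of the colored
sets with $m$ points is
\[
 q^m\sum_e(-1)^e\tr\bigl(x\,\Fr\mid H_e(\Br_m,V^{\otimes m})\bigr).
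\]
The eigenvalues of $\Fr$ on $H_e$ are algebraic and have absolute value at
most $q^{-e/2}$.
\end{lemma}
\begin{proof}
The $n$-th power map of $\mathbb G_m$ gives Kummer sheaves $\mathcal K_b$,
indexed by $b\in\Z/n$, and the $q$-th power map carries $\mathcal K_b$ to
$\mathcal K_{b/q}$. On the space $X_m$ of sets of $m$ distinct points of
the line, consider the lisse sheaf $\mathcal V$ with stalk
\[
 \mathcal V_\Sigma=\bigoplus_{c:\Sigma\to I}
 \det\bigl(\C^{\{z:\,c(z)\ \mathrm{odd}\}}\bigr)\otimes
 \bigotimes_{z\ne z'}\bigl(\mathcal K_{b([c(z)],[c(z')])}\bigr)_{z-z'} .
\]
Let the $q$-th power map act on the colors by $\sigma$. By the condition on
$b$, the sheaf then descends to the Witt vectors $W(\F_q)$. Over an
$\F_q$-point, Frobenius fixes the summands indexed by colored sets. With the
labeling of the $\mathcal K_b$ chosen to match $\iota$, geometric Frobenius
acts on such a summand by \eqref{eq:symbol}.

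On the ordered configuration space, $\mathcal V$ is a sum of tame rank one
sheaves. That space has a smooth compactification over $W(\F_q)$ with
relative normal crossings boundary. So the compactly supported cohomology
of the special and generic geometric fibers agree, compatibly with
Frobenius; compare \cite[Proposition 7.7]{EVW}. The same follows for $X_m$
by taking invariants under the symmetric group. Over $\C$ the space $X_m$
is aspherical. Braid groups are good in the sense of Serre, being virtually
iterated extensions of finitely generated free groups. Poincar\'e duality
therefore identifies $H_c^{2m-e}(X_m,\mathcal V)(m)$ with the homology in
degree $e$ of the braid group, or of its profinite completion, with
coefficients in the stalk at the base point \eqref{eq:base} for $m$ strands.
Take for $\gamma$ a lift of geometric Frobenius. The
Grothendieck--Lefschetz formula and Deligne's theorem~\cite{Deligne} give
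the last two assertions.

It remains to describe the stalk. For $a<a'$, the function $z_{a'}-z_a$ is
a monomial in the $t$'s times a polynomial with constant term one. It has
an $n$-th root with rational Puiseux coefficients, which $\gamma$ fixes.
Multiply it by a fixed $n$-th root of $-1$ to obtain a root of
$z_a-z_{a'}$. These roots identify the stalk with $V^{\otimes m}$. Choose
the root of $-1$ so that a half twist carries the root for the positive
difference to the root for the negative one. It then carries the latter to
the former times a primitive $n$-th root of unity, which gives the braid
action. Finally, $\gamma$ multiplies the roots for all negative differences
by the same $n$-th root of unity. This gives \eqref{eq:frob}.
\end{proof}

\subsection{The annular algebra}
For each $\lambda\in G$ adjoin an even color $e_\lambda$ of type $\lambda$
and variable $1$, called a \emph{marker}, and put
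$S=\bigoplus_\lambda\C e_\lambda$. The words of length $m+1$ with exactly
one marker span the representation of $\Br_{m+1}$ induced from the
representation $S\otimes V^{\otimes m}$ of $\Br_{1,m}$. Define
\[
 D=\bigoplus_{m\ge0}C_*(\Br_{1,m},S\otimes V^{\otimes m}),\qquad
 R=\bigoplus_{m\ge0}C_*(\Br_m,S\otimes V^{\otimes m}).
\]
The element $y_a$ multiplies $e_\lambda i_1\cdots i_m$ by
$\zeta^{b(\mu,[i_a])+b([i_a],\mu)}$, where
$\mu=\lambda+[i_1\cdots i_{a-1}]$. Hence the pairing
\begin{equation}\label{eq:product}
 (e_\lambda\wu)\cdot(e_\mu\wv)=
 \begin{cases}e_\lambda\wu\wv,&\mu=\lambda+[\wu],\\0,&\text{otherwise}\end{cases}
\end{equation}
is equivariant for \eqref{eq:stack}. Together with the Eilenberg--Zilber
map, it makes $D$ a differential graded algebra with subalgebra $R$.

We place the chains of degree $e$ on words of length $m$ in cohomological
degree $j=m-e$. To keep the Leibniz rule, we multiply the product of such a
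chain with a chain of degree $e'$ by $(-1)^{me'}$. Lemma~\ref{salvetti}
gives, coefficient by coefficient,
\begin{equation}\label{eq:betti}
 \sum_\alpha\dim H(D)_\alpha\,x^\alpha\le
 |G|\sum_{m\ge0}\Bigl(2\sum_{i\in I}x_i\Bigr)^m .
\end{equation}

\begin{proposition}\label{annular}
The algebra $D$ is admissible and has a small unit.
\end{proposition}
\begin{proof}
First consider $R^\circ=\bigoplus_mC_*(\Br_m,V^{\otimes m})$. The
resolutions of Lemma~\ref{salvetti} for the groups $\Br_m$ have generators
indexed by compositions of $m$, and they are multiplicative under
concatenation. The algebra they define is $\Omega(\Sh(I))$, for a
bicharacter obtained from the braiding by a change of sign and
dualization. This is the chain level computation behind
\cite[Theorem 1.3]{ETW}. Two multiplicative systems of free resolutions
define quasi-isomorphic algebras, because their tensor product maps to
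both. So $R^\circ$ is admissible, and it has a small unit $\Gamma^\circ$ by
Proposition~\ref{shuffle}. The multidegree gives $\Gamma^\circ$ a grading by
$G$. With the rule \eqref{eq:product}, $S\otimes\Gamma^\circ$ is therefore
a small unit for $R$.

The part of the bar construction for $D\otimes_RS$ on words of length $m$
is indexed by the subgroups
\[
 \Br_{1,m_0}\times\Br_{m_1}\times\dots\times\Br_{m_t}\subseteq\Br_{1,m},
 \qquad m_0\ge0,\quad m_1,\dots,m_t\ge1 .
\]
These are the subgroups generated by subsets of
$\{y_1,\beta_1,\dots,\beta_{m-1}\}$. By the Eilenberg--Zilber theorem, this
part is quasi-isomorphic to the total complex of the cube considered after
Lemma~\ref{salvetti}. So its cohomology lies in degree $j=0$. The same
argument with the generators \eqref{eq:second} applies to $S\otimes_RD$.
Both complexes are therefore small.

Put $X=D\otimes_RS$, so that $X_0=S$ and $S\otimes_DX\simeq B(R)$. There is
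a triangle
\[
 S\otimes_DX_{>0}\longrightarrow B(R)\longrightarrow B(D).
\]
In size $d$, the first term has a finite filtration with quotients
$B(D)_{d'}\otimes_SX_{d-d'}$, where $d'<d$. The cohomology of $B(R)$ lies in
degree zero. By induction on $d$, the cohomology of $B(D)_d$ is finite
dimensional and lies in degrees $j\le0$. Thus $D$ is admissible, and
Proposition~\ref{transfer} applies.
\end{proof}

\subsection{Analytic continuation}
\begin{proof}[Proof of Theorem~\ref{general}]
Replace the chains in $D$ by the continuous $\ell$-adic chains of the
profinite completions. These are obtained by taking the inverse limit over
finite quotients of the group and of an integral lattice of coefficients,
and then extending scalars. Since the groups are good, the result
$\widehat D$ is an algebra quasi-isomorphic to $D$.

Let $F$ act on the $m$-th summand of $\widehat D$ by $q^{m/2}\Fr$. By
Theorem~\ref{IM}, $\Fr$ commutes with \eqref{eq:stack}. Since $\kappa$ is a
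bicharacter, \eqref{eq:frob} is compatible with \eqref{eq:product}. Hence
$F$ is an automorphism of the differential graded algebra $\widehat D$. It
preserves the grading by $\Lambda=\Z^{(I/\sigma)}$.

Now pass to a minimal free model of $\widehat D$ over $S$, which is finite
dimensional in each size. The map $F$ lifts, up to homotopy, to an
endomorphism of this model. The lift is a quasi-isomorphism, so by
minimality it is an automorphism. By Lemma~\ref{lefschetz}, its eigenvalues
on $H^j$ have absolute value at most $q^{(m-e)/2}=q^{j/2}$.
Propositions~\ref{annular} and~\ref{trace} therefore provide a polynomial
$p$.

For $\sigma\lambda=\lambda$, let $Z_\lambda(x)$ be the generating series of
the colored sets with exactly one marker, of type $\lambda$. Applying
Lemma~\ref{lefschetz} to $m+1$ points, together with Shapiro's lemma, gives
\[
 Z_\lambda(x)=q\,T_\lambda(-\sqrt q\,x).
\]
By \eqref{eq:betti}, $p(-\sqrt q\,x)Z_\lambda(x)$ converges absolutely in
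the region \eqref{eq:region}. Finally, count colored sets together with a
point of $\F_q$. If the point is outside $\Sigma$, it acts as a marker of
type $0$. If it has color $i$, it acts as a marker of type $[i]$. Hence
\[
 qZ(x)=Z_0(x)+\sum_{\sigma i=i}x_iZ_{[i]}(x),
\]
and the polynomial $p(-\sqrt q\,x)$ has the required property.
\end{proof}

\section{Proof of Theorem~\ref{main}, Corollary~\ref{quartic} and Theorem~\ref{sawin}}\label{sec:proof}
\subsection{The moments}
\begin{proof}[Proof of Theorem~\ref{main}]
Put $\epsilon_a=1$ for $1\le a\le k_1$ and $\epsilon_a=-1$ for
$k_1<a\le k$. Take
\[
 G=(\Z/n)^2,\qquad\sigma(c,t)=(q^{-1}c,t),\qquad
 b\bigl((c,t),(c',t')\bigr)=ct'.
\]
We use two kinds of colors, all even. Each $c\in\Z/n$ with order in
$\mathcal O$ is a color of type $(c,0)$, size one and variable $y$. Each
nonzero $\mathbf m\in\Z_{\ge0}^k$ is a color of type
$(0,\sum_a\epsilon_am_a)$, size $|\mathbf m|=\sum_am_a$ and variable
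$u^{|\mathbf m|}$.

Let $z$ be a root of a prime $P$ of degree $e$. It can have color $c$
exactly when $(q^e-1)c=0$. The assignment
\[
 c\longmapsto\chi_P,\qquad\chi_P(f)=\iota\bigl(f(z)^{(q^e-1)c/n}\bigr),
\]
is a bijection from these colors to the characters modulo $P$ with order in
$\mathcal O$. So the points of the first kind describe a character
$\chi\in\mathcal F(N)$. The points of the second kind describe monic
polynomials $f_1,\dots,f_k$ prime to the conductor, the color recording the
orders of vanishing. Taking norms to $\F_{q^e}$ in \eqref{eq:symbol} gives
$a(\Sigma,c)=\prod_a\chi(f_a)^{\epsilon_a}$. Writing the $L$-functions in
the variable $u=q^{-s}$, we obtain
\[
 Z=\sum_{N\ge0}\mathcal M_N(u)y^N,\qquad
 \mathcal M_N(u)=\sum_{\chi\in\mathcal F(N)}
 L_q(u,\chi)^{k_1}L_q(u,\overline\chi)^{k_2}.
\]
For $N\ge1$, $\mathcal M_N$ is a polynomial of degree at most $kN$.

Put $u_0=q^{-1/2}$, and suppose that $|y|\le u_0/(4(n-1))$ and
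$|u|\le u_0/(6k)$. There are at most $k^e$ colors $\mathbf m$ of size $e$,
so
\[
 \sqrt q\sum_i|x_i|\le\frac14+\sum_{e\ge1}6^{-e}=\frac9{20}.
\]
Thus \eqref{eq:region} holds for a small $\eps$. Theorem~\ref{general}
gives a polynomial $p(y,u)$ with $p(0,0)=1$ such that
\[
 pZ=\sum_NQ_N(u)y^N,\qquad
 Q_N(u)\ll\bigl(4(n-1)\sqrt q\bigr)^N\quad\text{for }|u|\le\frac{u_0}{6k}.
\]
For large $N$, $Q_N$ is a polynomial of degree at most $kN+O(1)$. By the
maximum principle applied to the reversed polynomial,
\[
 Q_N(u)\ll(A'\sqrt q)^N\quad\text{for }|u|\le(1+\eta)u_0,\qquad
 A'=4(n-1)\bigl(6k(1+\eta)\bigr)^k .
\]
Choose $\eta>0$ so that $A'<A$.

Write $p=(u-u_0)^ep_1$ with $p_1(y,u_0)$ not identically zero. For large
$N$, the polynomial $Q_N$ is divisible by $(u-u_0)^e$. By the maximum
principle the quotient satisfies the same bound. Therefore
\[
 p_1(y,u_0)\sum_{N\ge1}\mathcal M_N(u_0)y^N
\]
is holomorphic for $|y|<(A'\sqrt q)^{-1}$. In this disk the generating
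series of the moments has finitely many poles, all algebraic. Apply
Cauchy's formula for its coefficients, and move the contour to a circle
without poles whose radius lies between $(A\sqrt q)^{-1}$ and
$(A'\sqrt q)^{-1}$. A pole at $y=\omega_j^{-1}$ contributes
$P_j(N)\omega_j^N$. This proves \eqref{eq:main}.

For the last assertion, let $t\in\F_q^\times$. For each $\sigma$-orbit of
colors $c$, of length $o$, choose a root of unity $\zeta_c$ with
$\zeta_c^o=\iota(t^{(q^o-1)c/n})$. Giving these colors the variable
$\zeta_cy$ inserts the factor $\chi(t)$ in the moment, and the proof is
unchanged. Now use orthogonality in $t$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{quartic}]
Take $n=4$, $\mathcal O=\{4\}$ and $N=2g/3+2$. The error in \eqref{eq:main}
is $O(A^{2g/3}q^{g/3})$, and $A^{2/3}\le q^\delta$ by hypothesis.
\end{proof}

\subsection{Axiomatic multiple Dirichlet series}\label{sec:sawin}
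Let $\psi$ have order $n$. For monic $f_2$, the symbol $(f_1/f_2)$ is $\psi$
evaluated at the product of the values of $f_1$ at the roots of $f_2$. For
$\mathbf d,\mathbf d'\in\Z_{\ge0}^r$ put
\[
 \langle\mathbf d,\mathbf d'\rangle=\sum_{i\le j}M_{ij}d_id'_j,\qquad
 \ell(\mathbf d)=\sum_iM_{ii}d_i .
\]
By \cite[Theorem 1.1]{Sawin}, for each $\mathbf d$ there is a finite set
$J(\mathbf d)$ of distinct Weil numbers $\alpha$, with nonzero integer
multiplicities $c_\alpha$, such that the following axioms hold.
\begin{enumerate}
\item If $\prod f_i$ and $\prod g_i$ are coprime, then
$a(\mathbf{fg})=a(\mathbf f)a(\mathbf g)
\prod_{i\le j}(f_i/g_j)^{M_{ij}}(g_i/f_j)^{M_{ij}}$.
\item $a(\mathbf f)=1$ if $\sum_i\deg f_i\le1$.
\item $a(P^{d_1},\dots,P^{d_r})=(P'/P)^{\ell(\mathbf d)}
\sum_{J(\mathbf d)}c_\alpha\alpha^{\deg P}$ for every prime $P$.
\item The coefficient of $x^{\mathbf d}$ in $Z$ is
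$\sum_{J(\mathbf d)}c_\alpha q^{|\mathbf d|}/\overline\alpha$.
\item $|\alpha|<q^{(|\mathbf d|-1)/2}$ if $|\mathbf d|\ge2$.
\end{enumerate}
Over $\F_{q^\nu}$ they hold with $\alpha^\nu$ in place of $\alpha$.

The coefficients are the trace function of the intermediate extension of
the Kummer sheaf of
\[
 \prod_i\operatorname{Res}(f_i',f_i)^{M_{ii}}
 \prod_{i<j}\operatorname{Res}(f_i,f_j)^{M_{ij}} .
\]
This function is homogeneous of degree
$\langle\mathbf d,\mathbf d\rangle-\ell(\mathbf d)$ in the roots. Scaling
the roots by $t$ therefore multiplies $a(\mathbf f)$ by that power of
$\psi(t)$. The point $(T^{d_1},\dots,T^{d_r})$ is fixed by scaling. Applying
this over all extensions of $\F_q$, we see that $J(\mathbf d)$ is empty
unless
\begin{equation}\label{eq:congruence}
 \ell(\mathbf d)\equiv\langle\mathbf d,\mathbf d\rangle\pmod n .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{sawin}]
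Take $G=(\Z/n)^r$, $\sigma=1$ and $b(\lambda,\mu)=\langle\mu,\lambda\rangle$,
and choose $\iota$ so that $\iota(t^{(q-1)/n})=\psi(t)$. For each
$\mathbf d\ne0$ and $\alpha\in J(\mathbf d)$, introduce $|c_\alpha|$ colors
of type $\mathbf d$ and size $|\mathbf d|$. If $c_\alpha>0$, they are even
with variable $\alpha x^{\mathbf d}$. Otherwise they are odd with variable
$-\alpha x^{\mathbf d}$. Frobenius permutes the roots of $P$ with sign
$(-1)^{\deg P-1}$. Hence axioms (1)--(3) and \eqref{eq:congruence} identify
$Z(x;q,\psi,M)$ with the resulting series of colored sets.

We must bound the number of colors. Put
$m_{\mathbf d}=\sum_{J(\mathbf d)}|c_\alpha|$ and
$m(x)=\sum_{\mathbf d\ne0}m_{\mathbf d}x^{\mathbf d}$. Let
$|\mathbf d|\ge2$. By axiom (4), the colored sets over $\F_{q^\nu}$ with at
least two points contribute
\[
 \sum_{J(\mathbf d)}c_\alpha\bigl(q^{|\mathbf d|}/\overline\alpha\bigr)^\nu
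 -\sum_{J(\mathbf d)}c_\alpha(q\alpha)^\nu
\]
to the coefficient of $x^{\mathbf d}$. By axiom (5), the numbers raised to
the power $\nu$ are all distinct. On the other hand, by
Lemmas~\ref{lefschetz} and~\ref{salvetti} this contribution is a signed sum
of $\nu$-th powers, and the number of terms is at most the coefficient of
$x^{\mathbf d}$ in $\sum_{e\ge2}2^{e-1}m(x)^e$. So that coefficient is at
least $2m_{\mathbf d}$. Hence, coefficient by coefficient,
\[
 m(x)\le x_1+\dots+x_r+\frac{m(x)^2}{1-2m(x)} .
\]
We have $\frac18+\frac{(1/6)^2}{1-1/3}=\frac16$. Induction on the
truncations of $m$ by total degree now gives $m(x)\le1/6$ whenever
$x_i\ge0$ and $\sum_ix_i\le1/8$.

By axioms (2) and (5), $|\alpha|\le q^{(|\mathbf d|-1)/2}$ for all
$\mathbf d\ne0$. So the left side of \eqref{eq:region} is at most
\[
 m\bigl(q^{1/2+\eps}|x_1|,\dots,q^{1/2+\eps}|x_r|\bigr)\le\frac16
 \qquad\text{when }\sum_i|x_i|\le\frac1{8q^{1/2+\eps}} .
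\]
Theorem~\ref{general} gives a polynomial with constant term one whose
product with $Z(x;q,\psi,M)$ converges absolutely in this region. Letting
$\eps\to0$ completes the proof.
\end{proof}

\end{document}
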